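\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Rep}{\mathsf{R}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}
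\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Zero contour of the inhomogeneous DGFF]{Convergence to SLE$_4$ of the zero contour of the Gaussian free field with random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gaussian free field; Schramm--Loewner evolution; random conductance model; percolation cluster}

\begin{abstract}
We study the planar discrete Gaussian free field among random conductances. The conductances satisfy a moment condition and are either positive and ergodic, or i.i.d.\ and supported on a supercritical percolation configuration. We prove that, for almost every environment and an explicit boundary height, the zero contour converges in the Hausdorff metric to SLE$_4$, jointly with the field. This carries a theorem of Schramm and Sheffield from periodic graphs over to disordered ones. Homogenization enters only through the quenched limit theorems for the Dirichlet Green's function due to Andres, Slowik and Sokol.
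\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
There are two kinds of scaling limits for the planar discrete Gaussian free field (DGFF). The first concerns spatial averages, which converge to those of the continuum field. The second concerns the geometry of the surface: Schramm and Sheffield \cite{SS09} proved that on a doubly periodic graph the contour separating positive from negative heights converges to the Schramm--Loewner evolution SLE$_4$. The second statement does not follow from the first. The contour is determined by the signs at individual vertices, and these are invisible to spatial averages.

For the DGFF among random conductances, limits of the first kind are now available even in degenerate environments \cite{ASS25}. In this article we prove the limit of the second kind. Thus the contour is conformally invariant in the limit although the graph has no periodicity, and although the environment need not have any mixing property. The result covers the free field on every supercritical Bernoulli percolation cluster of $\mathbb{Z}^2$.

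\subsection{The model}
Let $\omega=(\omega(e))$ be non-negative conductances on the nearest-neighbour edges of $\mathbb{Z}^2$, with law $\mathbb{P}$. Edges with $\omega(e)>0$ are called open.

\begin{assumption}\label{ass}
Either $\mathbb{P}$ is stationary and ergodic and all edges are open, or the conductances are i.i.d.\ with $\mathbb{P}[\omega(e)>0]>1/2$. In both cases there are $p,q>1$ with $1/p+1/q<1$ such that $\mathbb{E}[\omega(e)^p]$ and $\mathbb{E}[\omega(e)^{-q};\,\omega(e)>0]$ are finite for every $e$.
\end{assumption}

Write $\mathcal{C}_\infty$ for the infinite open cluster, $\theta=\mathbb{P}[0\in\mathcal{C}_\infty]$ and $\mathbb{P}_0=\mathbb{P}[\,\cdot\mid 0\in\mathcal{C}_\infty]$. The walk that crosses $e$ at rate $\omega(e)$ scales to a Brownian motion with a deterministic covariance matrix $\Sigma^2$, where $\Sigma$ is positive definite \cite{DNS18}. We draw the cluster in $\mathbb{R}^2=\mathbb{C}$ by the map $x\mapsto n^{-1}\Sigma^{-1}x$, which makes this limit isotropic. Set
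\[
 \sigma^2=\frac{2}{\theta\det\Sigma},\qquad \lambda=\sqrt{\pi/8}.
\]
Let $m_n$ give mass $(\theta n^2\det\Sigma)^{-1}$ to each vertex, so that $m_n$ tends to Lebesgue measure. For a bounded open set $V$, let $G^n_V$ be $\sigma^{-2}$ times the Green's function of the walk killed outside $V$. Let $\bar G_V$ be the Dirichlet Green's function of $-\Delta$.

\begin{theorem}[{\cite[Theorems~1.13 and~3.2]{ASS25}}]\label{thm:ASS}
Under Assumption~\ref{ass} the following holds $\mathbb{P}_0$-a.s.\ for every disc $B=B(0,N)$, $N\in\mathbb{N}$. Evaluated at nearest vertices, $G^n_B$ converges to $\bar G_B$ locally uniformly off the diagonal of $B\times B$. Moreover, $\iint G_B^n\,\md m_n\,\md m_n\to\iint\bar G_B\,\md x\,\md y$.
\end{theorem}

To define contours without ambiguity, we add straight edges of conductance zero to the open edges of $\mathcal{C}_\infty$ until we have a triangulation of the plane with vertex set $\mathcal{C}_\infty$. This may be done in any way, depending on $\omega$. If all edges are open, it amounts to choosing a diagonal in each square. We denote the rescaled triangulation by $\cT_n$. Its mesh tends to zero on bounded sets, since subcritical dual clusters have exponential tails.

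\begin{definition}[Zero contour]\label{def:contour}
Let $D_n$ be the Jordan domain bounded by a cycle of $\cT_n$. Let $a_n,b_n$ be the midpoints of two edges of the cycle; they split it into arcs $\partial^+_n$ and $\partial^-_n$. Let $\ph^n$ equal $\pm\sigma\lambda$ at the vertices of $\partial_n^\pm$, and let its values at the vertices in $D_n$ have density proportional to
\[
 \exp\Big(-\tfrac12\sum\nolimits_{\{x,y\}}\omega(\{x,y\})\,(\ph_x-\ph_y)^2\Big).
\]
Extend $\ph^n$ affinely to each triangle. The \emph{zero contour} $\gamma_n$ is the simple curve in the zero set of this extension that joins $a_n$ to $b_n$.
\end{definition}

\subsection{Main results}
Let $D$ be a Jordan domain whose boundary is split by two points $a\ne b$ into arcs $\partial^+$ and $\partial^-$. Let $\Phi$ be the continuum free field with covariance $\bar G_D$ and boundary values $\pm\lambda$ on $\partial^\pm$. By \cite{SS13}, $\Phi$ determines a zero level line $\gamma$, which is a chordal SLE$_4$ from $a$ to $b$.

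\begin{theorem}[Scaling limit of the zero contour]\label{thm:main}
Under Assumption~\ref{ass} the following holds for $\mathbb{P}_0$-a.e.\ $\omega$ and every choice of the triangulation. Suppose that the arcs $\partial_n^\pm$, suitably parametrized, converge uniformly to $\partial^\pm$. Then
\[
 \big(\sigma^{-1}\ph^n\mathbf{1}_{D_n}m_n,\ \gamma_n\big)\longrightarrow(\Phi,\gamma)\qquad\text{in law},
\]
where the first coordinate is taken in $H^{-s}(\mathbb{C})$ for any $s>1$, and the second in the Hausdorff metric.
\end{theorem}

\begin{remark}
The environment affects the limit only through the linear map $\Sigma$ and the boundary height $\sigma\lambda=(\pi/(4\theta\det\Sigma))^{1/2}$. For i.i.d.\ conductances $\Sigma$ is a multiple of the identity.
\end{remark}

A path of $\cT_n$ is called \emph{negative} (\emph{positive}) if the field is negative (positive) at all its vertices. Theorem~\ref{thm:main} rests on our second result, which requires no regularity of the domain.

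\begin{theorem}[Repulsion from a boundary of height $\sigma\lambda$]\label{thm:rep}
Under Assumption~\ref{ass} the following holds for $\mathbb{P}_0$-a.e.\ $\omega$. Let $D_n$ be any domains bounded by cycles of $\cT_n$ and contained in a fixed disc. Consider the DGFF in $D_n$ with constant boundary value $\sigma\lambda$. For every $\eps>0$, the probability that a negative path leads from a neighbour of $\partial D_n$ to distance $\eps$ from $\partial D_n$ tends to zero.
\end{theorem}

The closest earlier result is that of \cite{SS09} for doubly periodic weighted graphs. Its core is the height gap lemma, which is proved by showing that the field seen from a typical point of the contour has a unique local limit. Miller \cite{Mi10} extended this to homogeneous Ginzburg--Landau fields. Aru, Lupu and Sep\'ulveda \cite{ALS20b} proved convergence of a different interface, the boundary of a level set of the field on the cable system of $\mathbb{Z}^2$. On one side of that interface the heights are known exactly, so no height gap lemma is needed.

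For random conductances we refer to \cite[Section~6]{Bi11} for background. Convergence of the field is proved in \cite{CR24,ASS25}, and the maximum is studied in \cite{SZ24}. Loop-erased random walk on the percolation cluster converges to SLE$_2$ by \cite{YY11}; that proof uses an exact martingale observable built from the walk, which the DGFF contour lacks. As far as we know, the scaling limit of the contour had not been identified in any non-periodic ergodic environment, even for uniformly elliptic i.i.d.\ conductances.

\subsection{Main ideas and methods}
In \cite{ASS25} the convergence of averages of the killed Green's function is combined with an oscillation inequality, and thereby becomes a uniform pointwise statement. We use this idea twice. First, Theorem~\ref{thm:ASS} and planarity yield potential theory that is uniform over all simply connected domains, including the fractal ones cut out by the field. Second, we apply the same upgrade to the conditional mean of the field given its negative clusters. No information on microscopic scales is needed, and we never construct a local limit.

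Let $\alpha$ be the least boundary height, not below $\lambda$, for which the conclusion of Theorem~\ref{thm:rep} holds (in units with $\sigma=1$). Negative paths then stay close to the clusters of $\{\ph<\alpha\}$ on the cable system. Suppose that $\alpha>\lambda$. An exact crossing formula and the symmetry $\ph\mapsto-\ph$ produce \emph{gates}: squares that a cable path in $\{\ph<\alpha\}$ can cross but a negative path cannot. A counting argument shows that the tip of a cable cluster is, with high probability, out of reach of negative paths. It follows that the conditional mean along the negative clusters is smaller than $\alpha$ by a fixed amount. This contradicts the minimality of $\alpha$.

The cable system tools come from \cite{Lu16,LW18,ALS20b}, and we identify limits of cable clusters by the method of \cite{ALS20b}. The iteration over annuli in Lemma~\ref{lem:annuli} is adapted from \cite{MQ20,GM20}. Improving an optimal constant by adding bump functions is a strategy borrowed from the uniqueness proofs for Liouville quantum gravity metrics \cite{GM21,DG23}; it is related to the enhancement argument of \cite{AG91}.

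\subsection{Open problem}
On periodic graphs, \cite{SS09} also gives uniform convergence of curves modulo parametrization. We do not prove this here. It remains to exclude that $\gamma_n$ runs back and forth along an arc of $\gamma$.

\medskip
Section~\ref{sec:pot} contains potential theory and Gaussian estimates, and Section~\ref{sec:cable} treats level sets on the cable system. Theorems~\ref{thm:rep} and~\ref{thm:main} are proved in Sections~\ref{sec:rep} and~\ref{sec:limit}.

\section{Potential theory and Gaussian estimates}\label{sec:pot}
\subsection{Notation and preliminaries}
Fix $\omega$ for which Theorem~\ref{thm:ASS} and the spatial ergodic theorem hold. We multiply the conductances by $\sigma^2$, so that the boundary heights become $\pm\lambda$, and we usually drop $n$ from the notation.

All estimates are meant in the following sense. Given a bounded region and $r_*>0$, they hold for all large $n$, uniformly over sets in that region and length scales at least $r_*$. Constants $c,C$ and all parameters that we choose depend neither on the region nor on $r_*$, unless we say otherwise. For a disc $B$, the concentric disc with $t$ times the radius is $tB$.

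The \emph{cable system} is the union of the open edges of $\cT_n$, viewed as segments in the plane, with the resistance of each edge spread uniformly along it. Let $X$ be the associated diffusion, with laws $P_x$ and Dirichlet form $\cE$. For a bounded open $V\subset\mathbb{C}$, let $G_V$ be the Green's function of $X$ killed on leaving $V$, and let $\capa_V$ be the corresponding capacity. Let $\ph_V$ be the continuous centred Gaussian field on the cable system with covariance $G_V$. For domains as in Definition~\ref{def:contour}, its restriction to the vertices is the DGFF \cite{Lu16}. The law of $X$ on leaving $B(x,t)$, started from the cable point nearest to $x$, is denoted by $\nu_{x,t}$. A measure written as an argument of $\ph$ or $G_V$ is integrated against it.

A \emph{cable path} is a continuous path in the cable system, and a \emph{circuit} is a simple closed cable path. By planarity, a negative path cannot meet a circuit in $\{\ph>0\}$.

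We call $V$ \emph{admissible} if it is bounded and open and $V^c$ is connected. The \emph{depth} of $x$ is $d_V(x)=\dist(x,V^c)$.

We use the strong Markov property of \cite{Lu16}. Let $\ph$ be a free field in $V$ with deterministic boundary values. Let $K\supset V^c$ be an optional closed set, such as a set found by exploring clusters, and let $\cF_K$ be generated by $K$ and the field on $K$. Given $\cF_K$, the field is the harmonic extension of its values on $K$ plus a copy of $\ph_{V\setminus K}$. For a probability measure $\nu$ put
\[
 M_K=\EE[\ph(\nu)\mid\cF_K]-\EE[\ph(\nu)],\qquad
 \tau_K=(G_V-G_{V\setminus K})(\nu,\nu)=E_\nu[G_V(\nu,X_{T_K})],
\]
where $T_K$ is the hitting time of $K$. Computing the Laplace transform of $\ph(\nu)$ in two ways gives
\begin{equation}\label{eq:exp}
 \EE\big[\exp(aM_K-a^2\tau_K/2)\big]=1,\qquad a\in\mathbb{R}.
\end{equation}

\subsection{Consequences of the local limit theorem}
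\begin{lemma}\label{lem:pot}
Let $V$ and $V_n$ be admissible.
\begin{enumerate}[(i)]
\item Started in $B(x,r)$, the process $X$ makes a circuit around $B(x,r)$ before leaving $B(x,2r)$ with probability at least $c$. Moreover,
\[
 P_x[X\text{ leaves }B(x,r)\text{ before }V]\le C(d_V(x)/r)^c.
\]
\item If $h\ge0$ is harmonic in $2B$, then $\sup_Bh\le C\inf_Bh$. If $h$ is harmonic in $B$, then $\osc_{tB}h\le Ct^c\osc_Bh$ for $t<1$.
\item If $V_n^c\to V^c$ in the Hausdorff metric, then exit laws from $V_n$ converge to harmonic measure, and $G_{V_n}\to\bar G_V$ locally uniformly off the diagonal of $\mathbb{C}\times\mathbb{C}$.
\item If $d_V(x)\le R|x-y|$, then $G_V(x,y)\le C_R$. If $2t\le d_V(x)\le Rt$, then $G_V(\nu_{x,t},y)\le C_R\min\{1,(d_V(y)/t)^c\}$ for all $y$.
\item For fixed $t$ and a fixed region, $\sup\{G_V(\nu_{x,t},y):d_V(y)\le\eta\}$ tends to zero as $n\to\infty$ and then $\eta\to0$, uniformly in $x$ and $V$.
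\item If a connected compact set $F\subset V$ has points of depths $r$ and $\eta r$, with $\eta\le1/64$, then $\capa_V(F)\ge c\log(1/\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'$ be a disc compactly contained in $B=B(0,N)$, and let $x_n\to x\in B'$. For $y\in B\setminus\overline{B'}$ the function $G_B(\cdot,y)$ is harmonic in $B'$. By Theorem~\ref{thm:ASS}, any limit $\mu$ of the exit laws from $B'$ under $P_{x_n}$ satisfies $\bar G_B(\mu,y)=\bar G_B(x,y)$ for all such $y$. This identifies $\mu$ as harmonic measure. The same holds for a convergent sequence of discs, so exit laws from discs converge uniformly.

(i) By chaining small discs, $X$ follows a given curve to a given precision with probability bounded below. Take a curve that winds around $B(x,r)$ and crosses itself. For the second claim, note that $V^c$ meets every circuit around $B(x,2d_V(x))$, and apply the first claim on dyadic scales.

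(ii) By the maximum principle, some cable path from $\overline B$ to $\partial(2B)$ lies in $\{h\ge\sup_Bh\}$. By (i), $X$ hits it before leaving $2B$ with probability at least $c$. This proves the Harnack inequality, and the oscillation bound follows by iteration.

(iii) Let $X$ repeatedly exit the disc around its current position whose radius is half the depth. After a bounded number of steps it is close to the boundary with high probability, and by (i) it then exits nearby. So exit laws converge. Now use $G_{V_n}(x,y)=G_B(x,y)-E_x[G_B(X_{T_{V_n^c}},y)]$ for $x,y\in V$, and use (i) near $V^c$.

(iv) Let $S$ be the supremum of $G_V(x,\cdot)$ outside $B(x,r)$, where $r=|x-y|$, and assume $R\ge1$. Stopping $X$ on leaving $B(x,4Rr)$ and using (i) and (iii) gives $S\le C_R+(1-c)S$. Next, $G_V(\nu_{x,t},\cdot)$ is harmonic in $B(x,t)$ and equals $G_V(x,\cdot)$ outside. It is therefore bounded, and its decay follows from (i).

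(v) For a large disc $B$, the functions $g=G_B(\nu_{x,t},\cdot)$ converge uniformly to a continuous function, by (iii). For every $s>0$ and $d_V(y)\le\eta$,
\[
 G_V(\nu_{x,t},y)\le G_{B(y,s)}(\nu_{x,t},y)+C(\eta/s)^c\sup g\le\osc_{B(y,s)}g+C(\eta/s)^c\sup g .
\]

(vi) Choose $y_j\in F$ of depth $8^{-j}r$ for $1\le j\le k=\lfloor\log_8(1/\eta)\rfloor$. Put $\nu_j=\nu_{y_j,8^{-j-1}r}$ and $\mu=\sum_j\nu_j$. By (i), the equilibrium potential of $F$ has integral at least $ck$ against $\mu$. By (iv), $G_V(\nu_i,\nu_j)\le C8^{-c|i-j|}$. The Cauchy--Schwarz inequality gives $(ck)^2\le\capa_V(F)\,G_V(\mu,\mu)\le Ck\capa_V(F)$.
\end{proof}

\subsection{Comparison and decoupling}
By the ergodic theorem, a Lipschitz function $g$ supported in $B(x,r)$ satisfies $\cE(g)\le Cr^2\operatorname{Lip}(g)^2$. If $g$ vanishes outside $V$, the Cameron--Martin formula gives, for every event $E$,
\begin{equation}\label{eq:CM}
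\begin{gathered}
 \PP[\ph_V+g\in E]\le \mathrm{e}^{\cE(g)/2}\,\PP[\ph_V\in E]^{1/2},\\
 \big|\PP[\ph_V+g\in E]-\PP[\ph_V\in E]\big|\le\cE(g)^{1/2}.
\end{gathered}
\end{equation}
Let $\chi$ be a cut-off function of fixed shape. Suppose that, near the support of $\chi$, a possibly random function $H$ is harmonic in $V$ and zero outside $V$. Testing the equation with $\chi^2H$ shows that $\cE(\chi H)$ is the integral of $H^2$ against the energy measure of $\chi$. Hence
\begin{equation}\label{eq:cacc}
 \cE(\chi H)\le C\sup_{\operatorname{supp}\chi}H^2,\qquad \EE[\cE(\chi H)]\le C\sup_{\operatorname{supp}\chi}\EE[H^2].
\end{equation}

Two fields are \emph{comparable} on a set $W$ if, for each $p>0$, there is $p'>0$ such that any event determined by the field on $W$ that has probability at least $p$ for one of them has probability at least $p'$ for the other.

\begin{lemma}\label{lem:comp}
Let $W\subset V'\subset V$, where $W$ is compact and $V',V$ are discs or rectangles, be a configuration fixed up to similarities. Let $h$ be harmonic in $V'$ with $|h|\le M$. Then $\ph_V+h$ and $\ph_{V'}$ are comparable on $W$, and $p'$ depends only on $p$, $M$ and the configuration.
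\end{lemma}

\begin{proof}
Write $\ph_V+h=\ph_{V'}+H$, with $H$ independent of $\ph_{V'}$ and harmonic in $V'$. By Lemma~\ref{lem:pot}(iv), $\EE[H^2]$ is locally bounded in $V'$. Take $\chi$ equal to one on $W$ and supported in $V'$. By \eqref{eq:cacc}, $\cE(\chi H)$ is tight. Condition on $H$ and apply \eqref{eq:CM} with $g=\pm\chi H$.
\end{proof}

\begin{lemma}\label{lem:annuli}
For each $\Lambda\ge10$ there is $p_\Lambda>0$ with the following property. Let $B_j=B(x,r_0\Lambda^{-j})$, let $B_0\subset V$, and let $\ph$ be $\ph_V$ plus a constant. For $1\le j\le k$ let $E_j$ be an event determined by the field on $\frac12B_j\setminus B_{j+1}$, and assume that
\[
 \inf_{m\in\mathbb{R}}\PP[m+\ph_{B_j}\in E_j]\ge1-p_\Lambda .
\]
Then more than $k/4$ of these events fail for $\ph$ with probability at most $C'\Lambda^{-3k}$, where $C'$ depends only on $\Lambda$ and $\operatorname{diam}(V)/r_0$.
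\end{lemma}

\begin{proof}
By the Markov property, on $B_j$ we have $\ph_V=\xi_1+\dots+\xi_j+\ph_{B_j}$, with independent summands and $\xi_i$ harmonic in $B_i$. Let $Y_i$ be the supremum of $|\xi_i|$ on $\frac34B_i$. By the Harnack inequality, $Y_i$ is at most $C$ times the average of $|\xi_i|$ under the exit law from $\frac78B_i$. On that circle $\xi_i$ has bounded variance. Jensen's inequality gives $\EE[\mathrm{e}^{Y_1}]\le C'$ and $\EE[\mathrm{e}^{Y_i}]\le C_\Lambda$ for $i\ge2$.

Let $O_j$ be the oscillation of $\xi_1+\dots+\xi_j$ on $\frac34B_j$. Lemma~\ref{lem:pot}(ii) gives $\sum_{j\le k}O_j\le C\sum_{i\le k}Y_i$. So, for $M=M(\Lambda)$ large, more than $k/8$ of the $O_j$ exceed $M$ with probability at most $C'\Lambda^{-3k}$.

The field outside $B_j$ determines $O_j$ and $E_1,\dots,E_{j-1}$. Given this field, on $\{O_j\le M\}$, the event $E_j$ fails with probability at most $C_M\sqrt{p_\Lambda}$, by \eqref{eq:CM} and \eqref{eq:cacc}. More than $k/8$ such failures have probability at most $2^k(C_M\sqrt{p_\Lambda})^{k/8}$, and we choose $p_\Lambda$ small.
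\end{proof}

The exponent $3k$ lets us apply the lemma simultaneously to all $x$ in a grid of mesh proportional to $\Lambda^{-k}$.

\section{Level sets on the cable system}\label{sec:cable}
The \emph{sign clusters} of a field $\psi$ are the components of $\{\psi\ne0\}$ in the cable system. We recall two known facts.

\begin{prop}[\cite{Lu16,LW18,ALS20b}]\label{prop:iso}
Let $\psi$ be the free field in $V$ with boundary values $u\ge0$.
\begin{enumerate}[(i)]
\item The sign clusters have the law of the clusters formed by two independent Poisson processes: one of loops in $V$, whose law does not depend on $u$, and one of boundary-to-boundary excursions, which is empty if $u=0$. The clusters containing excursions are the ones attached to $\partial V$, and $\psi>0$ on them.

The loops and excursions that stay in $V'\subset V$ form the corresponding processes for $V'$, with boundary values $u$ on $\partial V$ and zero elsewhere. If $u\equiv s$, the excursions hitting a compact set $F\subset V$ have intensity $\frac12s^2\capa_V(F)$, and after hitting $F$ they evolve as $X$.
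\item Let $u=s$ on two disjoint parts $S_1,S_2$ of the boundary and $u=0$ elsewhere. Let $\mathcal{K}$ be the current into $S_2$ when $S_1$ has potential one and the rest of the boundary has potential zero. Then a cable path in $\{\psi>0\}$ joins $S_1$ to $S_2$ with probability $1-\exp(-2s^2\mathcal{K})$.
\end{enumerate}
\end{prop}

\subsection{Crossings and gates}
\begin{lemma}\label{lem:cross}
Let $V$ be a rectangle, and let $V'$ be a subrectangle whose sides $S_1,S_2$ lie on opposite sides of $V$. Let $\psi$ have boundary values $u\ge0$ on $\partial V$, with $u=s$ on $S_1\cup S_2$. Then $\{\psi>0\}$ joins $S_1$ to $S_2$ within $V'$ with probability at least $1-\exp(-2s^2\bar{\mathcal{K}})-o(1)$. Here $\bar{\mathcal{K}}>0$ is a continuous function of the aspect ratio of $V'$, and it equals $\pi^{-1}\log2$ for a square.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:iso} it suffices to show that the current $\mathcal{K}$ for $V'$ converges to its continuum analogue $\bar{\mathcal{K}}$. Let $W$ be a rectangle that has $S_1$ on its boundary and contains $\overline{V'}\setminus S_1$. Let $v$ and $v'$ be the probabilities of leaving $W$ and $V'$ through $S_1$, with $v'=0$ on $W\setminus V'$. Then $v-v'=G_W\mu$, where $\mu\ge0$ is the distribution of the current on $\partial V'\setminus S_1$. By Lemma~\ref{lem:pot}(i) and (iii), $v$, $v'$ and $G_W$ converge. Hence $\mu$ is locally bounded in $W$, and every vague limit has the same potential as the continuum current. Thus $\mu(S_2)\to\bar{\mathcal{K}}$.

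After a conformal map to the half-plane, $\bar{\mathcal{K}}=\pi^{-1}\int_{S_1}\int_{S_2}(x-y)^{-2}\,\md x\,\md y$. This is $\pi^{-1}$ times the logarithm of a cross-ratio, which is $2$ for a square.
\end{proof}

We say that $\ph$ has an \emph{$M$-net of mesh $\kappa$} in a set $W$ if every rectangle in $W$ with corners in $\kappa\mathbb{Z}^2$ and sides $\kappa$ and $2\kappa$ is crossed lengthwise by a cable path in $\{\ph>-M\}$ and by one in $\{\ph<M\}$. Apply Lemma~\ref{lem:cross} in a slight enlargement of each rectangle, and then Lemma~\ref{lem:comp}. For a fixed ratio between the mesh and the radius of $B$, this gives
\begin{equation}\label{eq:net}
 \PP\big[\ph_B\text{ has an $M$-net in }\tfrac12B\big]\longrightarrow1\qquad\text{as }M\to\infty.
\end{equation}
Crossings of the same type join up. In particular, they form circuits in every annulus of $W$ that is wide compared with the mesh.

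The next lemma is where the value of $\lambda$ matters. Given $0<a_1<a_2<a_3<1$, let
\[
 S=(-1,1)^2,\qquad Q=[-a_2,a_2]^2,\qquad J=[-a_3,a_3]\times[-a_1,a_1].
\]
A field $\ph$ has a \emph{horizontal gate} in $S$, at level $\alpha$, if a cable path in $\{\ph<\alpha\}$ crosses $J$ from left to right but no negative path crosses $Q$ from left to right. Vertical gates, and gates in other squares, are defined by applying similarities.

\begin{lemma}\label{lem:gate}
For each $\alpha>\lambda$ there are $a_1,a_2,a_3$ with the following property. Every square $S$ has an orientation, possibly depending on $n$, such that $\ph_S+h$ has a gate of that orientation with probability at least $c(\alpha,M)>0$, for every harmonic $h$ with $|h|\le M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:comp} it suffices to treat one bounded $h$. Let $\ph$ have boundary values $-\alpha$ on the left and right sides of $S$, and $\alpha$ on the other two. Apply Lemma~\ref{lem:cross} to $\alpha-\ph$ with $s=2\alpha$. Since
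\[
 \exp\big(-8\alpha^2\pi^{-1}\log2\big)=2^{-\alpha^2/\lambda^2}<\tfrac12 ,
\]
for $a_1$ close to one the set $\{\ph<\alpha\}$ crosses $J$ with probability at least $\frac12+c$. Likewise $\{\ph>-\alpha\}$ crosses the rotated rectangle $\mathrm{i}J$ vertically with probability at least $\frac12+c$. Both crossings occur with probability at least $2c$.

By planarity, $Q$ cannot have both a negative horizontal crossing and a positive vertical crossing. So with probability at least $2c$, either $\ph$ has a horizontal gate or $-\ph$ has a vertical gate. One of these events has probability at least $c$.
\end{proof}

\subsection{Clusters near the boundary}
The \emph{boundary cluster} of a subset of the cable system in $V$ is the union of $V^c$ with the closures of those of its components that reach $V^c$.

\begin{lemma}\label{lem:small}
Let $V$ be admissible, let $\psi$ have boundary values in $[0,s]$, and let $K$ be the boundary cluster of $\{\psi>0\}$. If $B(x,Rt)\subset V$ and $R\ge8$, then
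\[
 \PP[K\cap B(x,t)\neq\emptyset]\le Cs/\sqrt{\log R}.
\]
\end{lemma}

\begin{proof}
Take $\nu=\nu_{x,2t}$. Since $\psi\ge0$ on $K$, we have $M_K\ge-s$. Then \eqref{eq:exp} gives $\EE[\mathrm{e}^{-a^2\tau_K/2}]\ge\mathrm{e}^{-as}$ for $a>0$, and so $\PP[\tau_K\ge a^{-2}]\le3as$. If $K$ meets $B(x,t)$, then $X$ started from $\nu$ hits $K$ inside $B(x,5t)$ with probability at least $c$. On this disc $G_V(\nu,\cdot)\ge c\log R$, so $\tau_K\ge c\log R$.
\end{proof}

\begin{lemma}\label{lem:avoid}
Let $V$ be admissible and $p>0$.
\begin{enumerate}[(i)]
\item For each $\eps>0$ there is $\eta=\eta(\eps,p)>0$ such that, with probability at least $1-p$, no sign cluster of $\ph_V$ contains both a point of $B(x,r)$ of depth at least $\eps r$ and a point of depth at most $\eta r$.
\item There is $R=R(p)$ such that, if $d_V(x)\le r$, then with probability at least $1-p$ no sign cluster of $\ph_V$ joins $B(x,r)$ to $\partial B(x,Rr)$.
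\end{enumerate}
\end{lemma}

\begin{proof}
(i) Realize the sign clusters as loop clusters, and add independent excursions for the boundary value $s$. A cluster as in the statement is missed by all excursions with probability at most $(\eta/\eps)^{cs^2}$, by Lemma~\ref{lem:pot}(vi). If it is hit, the boundary cluster reaches depth $\eps r$ in $B(x,r)$. By Lemma~\ref{lem:small} and a covering, this has probability at most $Cs\eps^{-2}$. Choose $s$ small, and then $\eta$.

(ii) Let $R=4^{k+1}$ and $B_j=B(x,4^{-j}Rr)$ for $1\le j\le k$. Call $j$ blocked if no cable path on which the field is non-zero crosses $\frac12B_j\setminus B_{j+1}$. By \eqref{eq:net} and \eqref{eq:CM}, with probability at least $c$ the field $\ph_{B_j}$ has circuits of both signs in this annulus, and then $j$ is blocked. By the restriction property of the loops, the same lower bound holds for $\ph_{V\cap B_j}$.

Given the field outside $B_j$, we have $\ph_V=\ph_{V\cap B_j}+H_j$. Let $\chi_j$ be a cut-off between $\frac12B_j$ and $\frac34B_j$. Lemma~\ref{lem:pot}(iv) and \eqref{eq:cacc} give $\EE[\cE(\chi_jH_j)]\le C$. On $\{\cE(\chi_jH_j)\le M\}$, the index $j$ is blocked with conditional probability at least $c_M>0$. Hence no index is blocked with probability at most $2C/M+(1-c_M)^{k/2}$. Choose $M$ large, and then $k$.
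\end{proof}

\section{Repulsion from the boundary}\label{sec:rep}
Let $V$ be admissible, $\beta>0$ and $\ph=\beta+\ph_V$. Consider the negative paths that start at an endpoint of an edge of $\cT_n$ meeting $V^c$. Let $A$ be the union of $V^c$ and all edges of $\cT_n$ incident to a vertex of such a path. The set $A$ is closed, connected and optional. We study the property
\[
 \Rep(\beta):\qquad \lim_{n\to\infty}\ \sup_V\ \PP\Big[\sup_{x\in A}d_V(x)\ge\eps\Big]=0\quad\text{for all }\eps>0,
\]
where $V$ ranges over the admissible subsets of an arbitrary fixed disc. Clearly $\Rep(\beta)$ is monotone in $\beta$. We shall prove $\Rep(\lambda)$, which contains Theorem~\ref{thm:rep}.

Suppose that $\Rep(\alpha)$ holds, that $\ph$ has boundary values at most $\alpha$, and that $K$ is the boundary cluster of $\{\ph<\alpha\}$. Given $K$, the field in the admissible set $V\setminus K$ is $\alpha+\ph_{V\setminus K}$. Apply $\Rep(\alpha)$ to the parts of negative paths that follow an edge meeting $K$. This gives
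\begin{equation}\label{eq:contain}
 \sup_{x\in A}\dist(x,K)\longrightarrow0\qquad\text{in probability, uniformly in }V.
\end{equation}

\subsection{An a-priori bound}
\begin{lemma}\label{lem:apriori}
The set of $\beta\ge\lambda$ for which $\Rep(\beta)$ holds is a non-empty closed half-line.
\end{lemma}

\begin{proof}
Suppose that $\Rep(\beta+s)$ holds for all $s>0$. By Lemma~\ref{lem:small}, the boundary cluster of $\{\beta+\ph_V<\beta+s\}$ reaches depth $\eps/2$ with probability $O(s)$. With \eqref{eq:contain} this gives $\Rep(\beta)$. So the set is closed.

To see that it is non-empty, take $\Lambda=10$ in Lemma~\ref{lem:annuli}. By \eqref{eq:net} there is $M$ such that, with probability at least $1-p_\Lambda$, the annulus $\frac12B_j\setminus B_{j+1}$ contains circuits around $B_{j+1}$ in $\{\ph_{B_j}>-M\}$ and in $\{\ph_{B_j}<M\}$. Put $\beta=2M$. For every $m$, the field $m+\ph_{B_j}$ is then positive on one of these circuits or smaller than $\beta$ on one of them.

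Let $\ph=\beta+\ph_V$ and $\eta<\eps/4$. Apply Lemma~\ref{lem:annuli} on a grid, with $r_0=\eta/10$ and $k$ large. With probability as close to one as we like, every point of depth at least $\eta$ is surrounded by a circuit of diameter at most $\eta/10$ that lies in $\{\ph>0\}$ or in $\{\ph_V<0\}$.

Consider a negative path from depth $\eps$, stopped on reaching depth $\eta$. It crosses the circuit around each of its points, so all these circuits lie in $\{\ph_V<0\}$. Choose a minimal finite family of them whose interiors cover the path. No two of these interiors are nested, so two circuits with intersecting interiors meet. The union of the family is therefore connected. It lies in a sign cluster of $\ph_V$ that runs from depth $\eps/2$ to depth $2\eta$. By Lemma~\ref{lem:avoid}(i), this has small probability when $\eta$ is small.
\end{proof}

\subsection{The tip of a cable cluster}
Fix $\alpha>\lambda$ and a disc $U=B(z,r)$. For a field $\ph$, let $L$ be the boundary cluster of $\{\ph<\alpha\}$ in $U$. Let $\cN$ be the union of the negative paths in $U$ that start at an endpoint of an edge meeting $\partial U$. Let $w$ be a point of $L$ nearest to $z$, chosen by a fixed rule, and put
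\[
 \ell=|z-w|,\qquad \Delta=\dist(w,\cN).
\]
All these objects are determined by the field on $\overline U$.

\begin{prop}\label{prop:tip}
For all $\rho,p\in(0,1/2)$ there is $\eps>0$ with the following property. If $B\supset2U$ is a disc of radius $10r$ and $m\in\mathbb{R}$, then the field $\ph=m+\ph_B$ satisfies
\[
 \PP\big[\rho r\le\ell\le r/2,\ \Delta\le\eps r\big]\le p .
\]
\end{prop}

\begin{proof}
We show that a configuration in this event can be modified, at bounded cost and on any one of many scales $u$, so that $\Delta$ becomes of order $u$. The outcomes for different scales are disjoint.

Measure lengths in units of $r$. Choose $R\ge100$ so that the probability of a crossing in Lemma~\ref{lem:avoid}(ii), with ratio $R/6$, is at most $p/16$. Put
\[
 \Lambda=200R,\qquad r_j=\tfrac{1}{10}\rho\Lambda^{-j},\qquad u_j=r_j/(30R),\qquad \eps=u_k,
\]
where $k$ will be large. Let $F$ be the event in the statement.

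A \emph{frame} at scale $u=u_j$ is a pair $(x,e)$, where $x\in\frac{u}{10}\mathbb{Z}^2$ and $e$ belongs to a fixed finite $\frac1{100R}$-dense subset of the unit circle. In a frame we represent the point $x+uey$ by its coordinate $y$. The frame is \emph{adapted} to $\ph\in F$ if $|x-w|\le u/10$ and $|e-(z-w)/\ell|\le\frac1{100R}$. In that case
\begin{equation}\label{eq:flat}
 \big|\,|z-(x+uey)|-(\ell-u\re y)\big|\le u/2\qquad\text{for }|y|\le12R .
\end{equation}
In particular, $L$ does not meet $\{|y|\le12R,\ \re y\ge2\}$.

\smallskip
\textsc{Step 1.} We define the modification in a given frame. Let $S$ be the square of side $1/2$ centred at $2R$. Let $Q$ and $J$ be as in the definition of a gate, oriented according to Lemma~\ref{lem:gate}. Write $Y^\kappa$ for the $\kappa$-neighbourhood of a set $Y$.

Fix a polygonal strip $\Pi\subset\{|\im y|\le1\}$ that leads from the point $3/2$ to the point $5R$. It follows the real axis outside $B(2R,1)$, and it passes once through $Q$, lengthwise along $J$. Choose $\Pi$ and a small $\kappa>0$ so that $\Pi\supset J^\kappa$, and so that every curve in $\Pi^{2\kappa}$ from one side of $B(2R,1)$ to the other crosses $Q$ in the direction of $J$. Set
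\[
 Z^-=\big(\{1\le|y|\le2\}\cup\Pi\big)\setminus Q^\kappa,\qquad
 Z^+=\{|y|\le10R,\ \re y\ge3\}\setminus\Pi^\kappa .
\]
For $M$ to be chosen, let $f=(M+\alpha)\chi^+-M\chi^-$. Here $\chi^\pm$ are cut-off functions, linear on open edges, equal to one on $Z^\pm$ and supported in $(Z^\pm)^{\kappa/3}$. Then $\cE(f)$ is bounded in terms of $M$, $R$ and $\alpha$. Also $f\ge0$ near $Q$ and $f\le0$ on $J$, so adding $f$ preserves a gate.

Call a field \emph{prepared} if it has a gate in $S$, has an $M$-net of mesh $\kappa/100$ in $\{\frac12\le|y|\le12R\}$, and satisfies $|\cE(\ph,f)|\le M'$. The last expression is a finite sum over edges, and it is centred Gaussian with variance $\cE(f)$. The constant $M'$ is also chosen below.

Let $\ph'$ be obtained from $\ph$ by resampling the field in $B(2R,1)$ given its values outside. Then $\ph'$ has the same law as $\ph$. The modified field is $\ph''=\ph'+f$, and we write $L'',\cN'',w'',\Delta''$ for the associated objects.

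\smallskip
\textsc{Step 2.} Call the frame \emph{isolated} if no cable path in $\{\ph<\alpha\}\setminus L$ crosses $\{6\le|y|\le R\}$. We claim that if $\ph\in F$, the frame is adapted and isolated, and $\ph'$ is prepared, then
\begin{equation}\label{eq:outcome}
 u\le\Delta''\le20Ru,\qquad |w''-x|\le6Ru .
\end{equation}

On $L$ we have $\ph''\le\ph$, so $L\subset L''$. The low crossings of the net inside $Z^-$ lie in $\{\ph''<0\}$. The set $L$ crosses $\{1\le|y|\le2\}$ and therefore meets them. The path through the gate connects the two parts of $Z^-$. Hence $L''$ reaches the far end of $\Pi$, and \eqref{eq:flat} gives
\begin{equation}\label{eq:closer}
 |z-w''|\le\ell-(5R-2)u .
\end{equation}

Let $W=\{|y|<9R,\ \re y>4\}$. Every point of $\overline W\setminus\Pi^{2\kappa}$ is surrounded by a small circuit of the net in $Z^+$, on which $\ph''>\alpha$. Therefore $L''$ and $\cN''$ meet $\overline W$ only within $\Pi^{2\kappa}$. In particular, their paths can enter $W$ only inside $B(0,6)$.

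Suppose that $w''\notin W$. By \eqref{eq:closer}, $w''$ lies neither in $L$ nor in $B(0,R)$. Follow a path of $L''$ from $w''$ towards $\partial U$, and stop if it reaches $\overline{B(0,6)}$. This piece avoids $W$. Outside $W\cup B(0,6)$ we have $\ph\le\ph''$, so $\ph<\alpha$ along the piece, except possibly at $w''$. As $w''\notin L$, the piece does not meet $L$. It must therefore reach $\overline{B(0,6)}$, which contradicts isolation.

Thus $w''\in W\cap\Pi^{2\kappa}$, and its coordinate has real part at least $5R-3$. The unit disc around it lies in $W$. A path of $\cN''$ could reach this disc only by running along $\Pi^{2\kappa}$ through the gate, which is impossible. So $\Delta''\ge u$.

Finally, on $F$ some path of $\cN$ comes within $u$ of $w$. Its part before entering $B(0,12R)$ is not affected by the modification. So $\Delta''\le20Ru$, and \eqref{eq:outcome} is proved.

\smallskip
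\textsc{Step 3.} Call the frame \emph{typical} for $\ph$ if $\PP[\ph'\text{ is prepared}\mid\ph]\ge c_1$. This depends only on the field in $\{\frac12\le|y|\le12R\}$. For a point $x_0$ let $B_j=B(x_0,r_j)$, and let $E_j$ be the event that at least one of the following holds:
\begin{enumerate}[(a)]
\item all frames $(x,e)$ at scale $u_j$ with $|x-x_0|\le u_j/5$ are typical;
\item the annulus $B(x_0,4u_j)\setminus B(x_0,3u_j)$ contains a circuit around $x_0$ on which $\ph\ne\alpha$.
\end{enumerate}
This event is determined by the field on $\frac12B_j\setminus B_{j+1}$. We verify the hypothesis of Lemma~\ref{lem:annuli}.

By \eqref{eq:net} there is $m_0$ such that (b) has probability at least $1-p_\Lambda$ for $m+\ph_{B_j}$ whenever $|m|\ge m_0$. Now let $|m|\le m_0$, and fix one of the boundedly many frames in (a). The harmonic part of the field in $B(2R,1)$ is bounded on $B(2R,3/4)$ by a constant, with probability as close to one as we like. On that event, Lemmas~\ref{lem:comp} and~\ref{lem:gate} show that $\ph'$ has a gate with conditional probability at least some $2c_1>0$. Having fixed $c_1$, choose $M$ and then $M'$ so large that the other two conditions for being prepared fail with probability much smaller than $c_1p_\Lambda$. By Markov's inequality, (a) then has probability at least $1-p_\Lambda$.

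Apply Lemma~\ref{lem:annuli} to all $x_0\in\frac{u_k}{100}\mathbb{Z}^2\cap U$. Except on an event of probability at most $C\Lambda^{-k}$, at least $3k/4$ of the events $E_j$ hold at the grid point $x_0$ nearest to $w$. From here on, $C$ may depend on $\alpha$, $\rho$ and $p$, but not on $k$ or $m$.

On $F$, alternative (b) is impossible at this $x_0$. Indeed, $L$ crosses the annulus, so the circuit would lie in $\{\ph<\alpha\}$ and belong to $L$. But the circuit enters $B(z,\ell)$.

\smallskip
\textsc{Step 4.} On $\{\rho\le\ell\le1/2\}$ choose an adapted frame at each scale, as a function of $L$. Given $\cF_L$, the field in the admissible set $U\setminus L$ has boundary values at least $\alpha$, so it dominates $\alpha+\ph_{U\setminus L}$. By the choice of $R$, each chosen frame fails to be isolated with probability at most $p/16$. So more than $k/4$ of them fail with probability at most $p/4$.

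Let $N$ be the number of frames, at all scales $u_1,\dots,u_k$, that are adapted, isolated and typical. We have shown that
\[
 \EE[N;F]\ge\tfrac k2\big(\PP[F]-p/4-C\Lambda^{-k}\big).
\]
On prepared fields, the Cameron--Martin density $\exp(-\cE(\ph,f)-\cE(f)/2)$ is bounded below. By Step 2, each fixed frame at scale $u$ therefore satisfies
\begin{align*}
 c_1\,\PP[F,\text{ the frame is counted in }N]
 &\le\PP[\ph'\text{ is prepared and }\eqref{eq:outcome}\text{ holds}]\\
 &\le C\,\PP[u\le\Delta\le20Ru,\ |w-x|\le6Ru].
\end{align*}
At each scale only boundedly many frames have $|w-x|\le6Ru$, and the intervals $[u_j,20Ru_j]$ are disjoint. Summing over frames and scales gives $\EE[N;F]\le C$. Hence $\PP[F]\le p$ for large $k$.
\end{proof}

\subsection{Lowering the boundary height}
\begin{prop}\label{prop:improve}
If $\alpha>\lambda$ and $\Rep(\alpha)$ holds, then $\Rep(\alpha-\delta)$ holds for some $\delta\in(0,\alpha-\lambda)$.
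\end{prop}

\begin{proof}
The number $\delta$ will be fixed in Step 2 and will depend only on $\alpha$. Put $\beta=\alpha-\delta$ and $\ph=\beta+\ph_V$, where $V=V_n$ is any uniformly bounded sequence of admissible sets. The set $O=V\setminus A$ is admissible, and given $\cF_A$ we have $\ph=h+\ph_O$ with $h$ harmonic in $O$. The process $X$ leaves $O$ either in $V^c$ or at a vertex where $\ph\ge0$, so $h\ge0$.

\smallskip
\textsc{Step 1.} We bound $h$ from above, first on average and then pointwise. Let $K$ be the boundary cluster of $\{\ph<\alpha\}$, and let $\nu=\nu_{x,t}$ with $t$ fixed. Then $\EE[\ph(\nu)\mid\cF_K]\le\alpha$. Moreover,
\[
 \EE\Big[\big(\EE[\ph(\nu)\mid\cF_{K\cup A}]-\EE[\ph(\nu)\mid\cF_K]\big)^2\Big]
 =\EE\Big[E_\nu\big[G_{V\setminus K}(\nu,X_{T_{K\cup A}})\big]\Big],
\]
which tends to zero by \eqref{eq:contain} and Lemma~\ref{lem:pot}(v). Conditioning on $\cF_A$ gives
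\begin{equation}\label{eq:avg}
 \EE\big[(\EE[\ph(\nu)\mid\cF_A]-\alpha)_+\big]\longrightarrow0 .
\end{equation}
If $x$ is a cable point with $d_O(x)>t$, the conditional expectation equals $h(x)$. By Lemma~\ref{lem:pot}(ii), $h(y)\le(1+C\kappa^c)h(x)$ for $|y-x|\le\kappa t$. Using \eqref{eq:avg} on a fine finite grid, we obtain
\begin{equation}\label{eq:sup}
 \EE\Big[\sup_{d_O(y)\ge s}(h(y)-\alpha)_+\Big]\longrightarrow0\qquad\text{for every }s>0 .
\end{equation}

\smallskip
\textsc{Step 2.} Fix $\eps_0>0$ and vertices $z=z_n$ with $d_V(z)\ge\eps_0$. Run $X$ from $z$, independently of the field. For $\eta,t<\eps_0/100$ and a much smaller $s$, let
\begin{gather*}
 S_1=\inf\{v:h(X_v)\le\alpha-2\delta\},\qquad S_2=\inf\{v:d_O(X_v)\le s\},\\
 T_\eta=\inf\{v:d_V(X_v)\le\eta\}.
\end{gather*}
Split the event $\{d_O(z)>t\}$ into three parts,
\[
 I_1:\ S_1\le S_2\wedge T_\eta,\qquad I_2:\ S_2\le T_\eta\text{ and }S_2<S_1,\qquad I_3:\ T_\eta<S_1\wedge S_2 .
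\]
Put $r_j=\frac14(t\wedge\eta)10^{-j}$ and $s=r_{k+3}$. We claim that for a suitable $\delta$, and for all $t$ and $\eta$,
\begin{equation}\label{eq:I2}
 \lim_{k\to\infty}\limsup_{n\to\infty}\PP[I_2]=0 .
\end{equation}

On $I_2$ let $x\in s\mathbb{Z}^2$ be nearest to $X_{S_2}$. There are $O(10^{2k})$ possibilities for $x$. We have $d_O(x)\le2s$, $B(x,r_0)\subset V$ and $z\notin B(x,r_0)$. Let $C_j=\partial B(x,r_j/4)$, and let $Y_j$ be the point where $X$ first hits $C_j$. Call $j\le k$ \emph{thin} if $d_O(Y_j)<\rho r_j$.

For fixed $x$ and given $A$, the process goes from a thin $Y_j$ to $C_{j+1}$ within $O$ with probability at most $C\rho^c$. Choose $\rho$ so small that $2^k(C\rho^c)^{k/4}\le10^{-3k}$. Then the probability that $I_2$ occurs with more than $k/4$ thin indices is $O(10^{-k})$. We also take $\rho$ so small that Lemma~\ref{lem:avoid}(ii) holds with $p=1/32$ and ratio $1/(20\rho)$.

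On each circle $C_j$ fix a $\rho r_j/10$-dense set of at most $C/\rho$ points. For each such point $y$, define $L,\cN,w,\ell,\Delta$ in the disc $U=B(y,r_j/10)$. Let $E_j$ be the event that none of these points $y$ has
\[
 \rho r_j/2\le\ell\le r_j/20\qquad\text{and}\qquad\Delta\le\eps r_j .
\]
By Proposition~\ref{prop:tip} we can fix $\eps<\rho/2$ so that Lemma~\ref{lem:annuli} applies to these events with $\Lambda=10$. Outside an event of probability $O(10^{-k})$, on $I_2$ at least $k/2$ indices $j$ are not thin and satisfy $E_j$.

Let $j$ be any index that is not thin, and write $r=r_j$. The set $A$ meets $C_j$. Moving from $Y_j$ along $C_j$, we find a point $y$ of the dense set with
\[
 0.9\rho r\le d_O(y)\le1.1\rho r,
\]
joined to $Y_j$ by an arc on which $d_O\ge0.9\rho r$. This choice depends only on $\cF_A$ and $X$. Let $H_j$ be the following event: there is a point $w\in B(y,2\rho r)$ such that $d_O\ge\eps r/3$ on the segment $[y,w]$, and a cable path in $\{\ph\le\alpha\}$ joins $w$ to $\partial U$.

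We first show that $E_j$ implies $H_j$, outside an event whose probability tends to zero. Since $K\cap U\subset L$, by \eqref{eq:contain} we may assume that $A$ is within distance $o(1)$ of $L$. Then $\ell<2\rho r$, and $A$ misses $B(y,\ell-o(1))$. Let $w$ be the point of $L$ nearest to $y$. If $\ell<\rho r/2$, then $d_O\ge0.4\rho r$ on $[y,w]$. Otherwise $E_j$ gives $\Delta>\eps r$. Near $w$, every point of $A$ lies on an edge incident to $\cN$, so $A$ also misses $B(w,\eps r-o(1))$. The two discs together contain the $\eps r/3$-neighbourhood of $[y,w]$.

Next we show that $H_j$ is unlikely given $\cF_A$ and $X$. Choose $\eta_1<\eps/3$ by Lemma~\ref{lem:avoid}(i), for the depth $\eps r/3$ and $p=1/32$. On $H_j$, stop the path from $w$ when it reaches $\partial U$ or $\{d_O\le\eta_1r\}$. The stopped path lies in the component $W$ of $\{d_O\ge\eta_1r\}\cap B(x,r)$ that contains $Y_j$.

By \eqref{eq:sup} we may restrict to the $\cF_A$-measurable event that $h\le\alpha+\delta$ on $\{d_O\ge\eta_1r_k/2\}$. On $I_2$ we have $h(Y_j)>\alpha-2\delta$. A Harnack chain for $\alpha+\delta-h$ gives $h>\alpha-C_1\delta$ on $W$, where $C_1$ depends only on $\eta_1$. Hence the stopped path lies in $\{\ph_O-C_1\delta\chi<0\}$. Here $\chi$ is a cut-off supported in $O$, equal to one on $W$, with $\cE(\chi)\le C\eta_1^{-2}$.

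By the two parts of Lemma~\ref{lem:avoid}, the set $\{\ph_O<0\}$ contains such a path with probability at most $1/16$. We now fix $\delta$ so small that $C_1\delta\,\cE(\chi)^{1/2}\le1/16$. Then \eqref{eq:CM} gives $\PP[H_j\mid\cF_A,X]\le1/8$.

By Markov's inequality, the conditional probability that $H_j$ occurs for $k/2$ non-thin indices is at most $1/4$. Since $I_2$ is determined by $\cF_A$ and $X$,
\[
 \PP[I_2]\le\tfrac14\PP[I_2]+O(10^{-k})+o(1).
\]
This proves \eqref{eq:I2}. The constants $\rho,\eps,\eta_1,\delta$ were chosen in this order and depend only on $\alpha$.

\smallskip
\textsc{Step 3.} We treat $I_3$. Put $q_n(\eta)=\PP[T_A\le T_\eta]$. Pass to a subsequence along which $q_n(\eta)\to q(\eta)$ for all rational $\eta$. As $\eta\downarrow0$, $q(\eta)$ increases to a limit $q_0$.

Let $Y=X_{T_\eta}$, which is independent of the field, and let $\pi=P_Y[T_A\le T_{\eta^2}]$, computed with $A$ fixed. The Markov property gives
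\[
 \EE[\pi;I_3]\le q_n(\eta^2)-q_n(\eta).
\]
If $\pi<c$, then $A$ misses $B(Y,\eta/3)$, by Lemma~\ref{lem:pot}(i). For $\nu=\nu_{Y,\eta/4}$ we then have $M_A=h(Y)-\beta$, and $\tau_A\le C(\pi+\eta^c)$ by Lemma~\ref{lem:pot}(iv). Also, \eqref{eq:exp} implies
\[
 \PP[M_A\ge b,\ \tau_A\le b']\le\exp(-b^2/(2b')),\qquad b,b'>0.
\]
So $(h(Y)-\beta)_+\mathbf{1}_{I_3}$ tends to zero in probability as $n\to\infty$ and then $\eta\to0$. By \eqref{eq:sup} it is at most $\delta$, up to an error that vanishes in $L^1$. Therefore
\begin{equation}\label{eq:I3}
 \limsup_{n\to\infty}\EE\big[(h(Y)-\beta)_+;I_3\big]\le\zeta(\eta),
\end{equation}
where $\zeta(\eta)$ does not depend on $t$ or $k$ and tends to zero with $\eta$.

\smallskip
\textsc{Step 4.} Let $I_0=\{d_O(z)\le t\}$. By \eqref{eq:contain} and Lemma~\ref{lem:small}, $\limsup_n\PP[I_0]\to0$ as $t\to0$.

The variable $\EE[\ph(\nu_{z,t})\mid\cF_A]-\beta$ has mean zero. On $I_0$ we bound it by \eqref{eq:avg}. Outside $I_0$ it equals $h(z)-\beta$, and we stop the martingale $h(X)$ at time $S_1\wedge S_2\wedge T_\eta$. Using \eqref{eq:sup} on $I_2$ and \eqref{eq:I3} on $I_3$, we get
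\[
 0\le\delta\PP[I_0]-\delta\PP[I_1]+\delta\PP[I_2]+\zeta(\eta)+o(1).
\]
Since $\{T_A\le T_\eta\}\subset I_0\cup I_1\cup I_2$, it follows that
\[
 q_n(\eta)\le2\PP[I_0]+2\PP[I_2]+\zeta(\eta)/\delta+o(1).
\]
Let $n\to\infty$, $k\to\infty$, $t\to0$ and $\eta\to0$, in this order. We obtain $q_0=0$.

If $A$ meets $B(z,\eps_0/4)$, then $T_A\le T_\eta$ with conditional probability at least $c$. So $A$ meets this disc with probability tending to zero. The sequences $V_n$ and $z_n$ were arbitrary, and boundedly many such discs cover $\{d_V\ge2\eps_0\}$. This proves $\Rep(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
By Lemma~\ref{lem:apriori} there is a least $\alpha\ge\lambda$ for which $\Rep(\alpha)$ holds. By Proposition~\ref{prop:improve} it equals $\lambda$.
\end{proof}

\section{Scaling limit of the zero contour}\label{sec:limit}
We need two results on the continuum field. For an open set $V$, let $\Phi_V$ denote a centred field with covariance $\bar G_V$.

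\begin{theorem}\label{thm:cont}
Let $D$ be a Jordan domain.
\begin{enumerate}[(i)]
\item \cite{SS13} Let $\Phi$ have boundary values $\pm\lambda$ on $\partial^\pm$. Its level line $\gamma$ is a function of $\Phi$ and is an SLE$_4$, hence a simple curve that meets $\partial D$ only in $a$ and $b$. Let $D^\pm$ be the component of $D\setminus\gamma$ adjacent to $\partial^\pm$. Given $\gamma$, the field $\Phi$ is the sum of two independent fields $\pm\lambda\mathbf{1}_{D^\pm}+\Phi_{D^\pm}$.
\item \cite[Theorem~4.3]{ALS20a} Let $\Phi$ have piecewise constant boundary values at most $\lambda$. There is a connected compact set $K$ with $\partial D\subset K\subset\overline D$, such that $K\cap D$ has zero area and
\begin{equation}\label{eq:FPS}
 \Phi=\lambda-\mu+\Phi'\qquad\text{in }D.
\end{equation}
Here $\mu$ is a non-negative measure on $K$ and, given $(K,\mu)$, the field $\Phi'$ has the law of $\Phi_{D\setminus K}$. This \emph{first passage set} is a function of $\Phi$, and any set coupled with $\Phi$ that has these properties equals it a.s.
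\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend $\ph^n$ to the free field $\ph$ on the cable system in $D_n$. Let $K_n^-$ and $K_n^+$ be the boundary clusters of $\{\ph<\lambda\}$ and $\{\ph>-\lambda\}$. Put $\Phi_n=\ph\mathbf{1}_{D_n}m_n$.

\smallskip
\textsc{Step 1.} We identify the limits of $K_n^\pm$. The two parts of Theorem~\ref{thm:ASS} together show that the integral of $G_B$ over $\{|x-y|\le t\}$, with respect to $m_n\otimes m_n$, vanishes as $n\to\infty$ and then $t\to0$. Since $G_{V_n}\le G_B$, Lemma~\ref{lem:pot}(iii) gives convergence of the covariances of $\ph_{V_n}m_n$ to those of $\Phi_V$ whenever $V_n^c\to V^c$. The means of $\Phi_n$ converge by the same lemma. The Fourier transform of $\Phi_n$ has uniformly bounded second moments, which gives tightness in $H^{-s}$ for $s>1$. Thus $\Phi_n\to\Phi$ in law.

By the Markov property, in $D_n$ we have
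\[
 \Phi_n=\lambda m_n-\mu_n+\ph_{D_n\setminus K_n^-}\,m_n,\qquad \mu_n=(\lambda-\ph)\mathbf{1}_{K_n^-\cap D_n}\,m_n\ge0 .
\]
The measures $\mu_n$ have bounded expected mass. Pass to a subsequence along which $(\Phi_n,\mu_n,K^-_n,K^+_n,\gamma_n)$ converges in law to some $(\Phi,\mu,K^-,K^+,\Gamma)$, and couple so that the convergence is almost sure. By the preceding paragraph, \eqref{eq:FPS} holds for $K^-\cap\overline D$. By Lemma~\ref{lem:small}, a fixed point of $D$ lies in $K^-$ with probability zero, so $K^-\cap D$ has zero area. Hence $K^-\cap\overline D$ is the first passage set of $\Phi$.

On the other hand, consider the union of $\partial D$, $\gamma$ and the first passage set of the field in $D^-$. By Theorem~\ref{thm:cont}(i), it also has the properties in Theorem~\ref{thm:cont}(ii). By uniqueness, $K^-\cap D^+=\emptyset$. By symmetry, $K^+\cap D^-=\emptyset$.

\smallskip
\textsc{Step 2.} Each edge crossed by $\gamma_n$ has one endpoint joined to $\partial_n^-$ by a negative path, and one joined to $\partial_n^+$ by a positive path. Since $\Rep(\lambda)$ holds, \eqref{eq:contain} applies to $\ph$ and to $-\ph$. It gives
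\begin{equation}\label{eq:Gamma}
 \Gamma\subset K^-\cap K^+\cap\overline D\subset\gamma\cup\partial D .
\end{equation}

\smallskip
\textsc{Step 3.} We exclude that $\Gamma$ runs along $\partial D$. Let $y\in\partial^+\setminus\{a,b\}$, let $p>0$, and let $t$ be so small that $B(y,3t)$ misses $\partial^-$. We claim that there is $\eta>0$ such that, for large $n$, with probability at least $1-p$ the disc $B(y,t)$ contains a positive path from $\partial_n^+$ to distance $\eta$ from $\partial D$.

In $B(y,2t)$ the field differs from $\lambda+\ph_{D_n}$ by a bounded harmonic function that vanishes on $\partial D_n$. By \eqref{eq:CM} and \eqref{eq:cacc}, it suffices to prove the claim for $\lambda+\ph_{D_n}$. Take $t'$ much smaller than $t$. Choose a segment $F\subset D\cap B(y,t')$ that leads from a fixed point towards its nearest boundary point and ends at depth $2\eta$. By Lemma~\ref{lem:pot}(i), an excursion that hits $F$ continues to $\partial D_n$ inside $B(y,t)$ with probability at least $1/2$. By Proposition~\ref{prop:iso}(i), the claim therefore fails with probability at most $\exp(-\lambda^2\capa_{D_n}(F)/4)$. By Lemma~\ref{lem:pot}(vi), this is small when $\eta$ is small.

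Now let $I$ be a compact subarc of $\partial^+\setminus\{a,b\}$. Choose points $y',y''\in\partial^+\setminus\{a,b\}$ on either side of $I$. Take $t$ so small that $B(y',2t)$ and $B(y'',2t)$ are disjoint, miss $I$, and with probability at least $1-p$ miss $\overline{D^-}$. With probability at least $1-3p$, the claim provides positive paths in both discs, with inner endpoints in $D^+$. Join these endpoints by a curve in a compact subset of $D^+$, which may depend on $\gamma$, $t$ and $\eta$ but not on $n$.

The contour $\gamma_n$ cannot meet the two positive paths, and by \eqref{eq:Gamma} it misses the joining curve for large $n$. Together they separate a fixed neighbourhood of $I$ from $a_n$ in $D_n$. Hence $\PP[\Gamma\cap I\ne\emptyset]\le3p$. Since $p$ and $I$ are arbitrary, and the same argument applies to $\partial^-$, we conclude that $\Gamma\subset\gamma$ a.s.

The set $\Gamma$ is connected and contains $a$ and $b$, and $\gamma$ is a simple curve with these endpoints. So $\Gamma=\gamma$. Every subsequential limit of $(\Phi_n,\gamma_n)$ is therefore $(\Phi,\gamma)$.
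\end{proof}

\begin{thebibliography}{10}

\bibitem{AG91}
M.~Aizenman and G.~Grimmett.
Strict monotonicity for critical points in percolation and ferromagnetic models.
{\em J. Stat. Phys.}, 63:817--835, 1991.

\bibitem{ASS25}
S.~Andres, M.~Slowik, and A.-L. Sokol.
Scaling limit of the discrete Gaussian free field with degenerate random conductances.
arXiv:2508.17369, 2025.

\bibitem{ALS20a}
J.~Aru, T.~Lupu, and A.~Sep\'ulveda.
First passage sets of the 2D continuum Gaussian free field.
{\em Probab. Theory Related Fields}, 176:1303--1355, 2020.

\bibitem{ALS20b}
J.~Aru, T.~Lupu, and A.~Sep\'ulveda.
The first passage sets of the 2D Gaussian free field: convergence and isomorphisms.
{\em Comm. Math. Phys.}, 375:1885--1929, 2020.

\bibitem{Bi11}
M.~Biskup.
Recent progress on the random conductance model.
{\em Probab. Surv.}, 8:294--373, 2011.

\bibitem{CR24}
L.~Chiarini and W.~M. Ruszel.
Stochastic homogenization of Gaussian fields on random media.
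{\em Ann. Henri Poincar\'e}, 25:1869--1895, 2024.

\bibitem{DNS18}
J.-D. Deuschel, T.~A. Nguyen, and M.~Slowik.
Quenched invariance principles for the random conductance model on a random graph with degenerate ergodic weights.
{\em Probab. Theory Related Fields}, 170:363--386, 2018.

\bibitem{DG23}
J.~Ding and E.~Gwynne.
Uniqueness of the critical and supercritical Liouville quantum gravity metrics.
{\em Proc. Lond. Math. Soc.}, 126:216--333, 2023.

\bibitem{GM20}
E.~Gwynne and J.~Miller.
Local metrics of the Gaussian free field.
{\em Ann. Inst. Fourier}, 70:2049--2075, 2020.

\bibitem{GM21}
E.~Gwynne and J.~Miller.
Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$.
{\em Invent. Math.}, 223:213--333, 2021.

\bibitem{Lu16}
T.~Lupu.
From loop clusters and random interlacements to the free field.
{\em Ann. Probab.}, 44:2117--2146, 2016.

\bibitem{LW18}
T.~Lupu and W.~Werner.
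The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph.
{\em Probab. Theory Related Fields}, 171:775--818, 2018.

\bibitem{Mi10}
J.~Miller.
Universality for SLE(4).
arXiv:1010.1356, 2010.

\bibitem{MQ20}
J.~Miller and W.~Qian.
The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions.
{\em Probab. Theory Related Fields}, 177:677--709, 2020.

\bibitem{SS09}
O.~Schramm and S.~Sheffield.
Contour lines of the two-dimensional discrete Gaussian free field.
{\em Acta Math.}, 202:21--137, 2009.

\bibitem{SS13}
O.~Schramm and S.~Sheffield.
A contour line of the continuum Gaussian free field.
{\em Probab. Theory Related Fields}, 157:47--80, 2013.

\bibitem{SZ24}
F.~Schweiger and O.~Zeitouni.
The maximum of log-correlated Gaussian fields in random environment.
{\em Comm. Pure Appl. Math.}, 77:2778--2859, 2024.

\bibitem{YY11}
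A.~Yadin and A.~Yehudayoff.
Loop-erased random walk and Poisson kernel on planar graphs.
{\em Ann. Probab.}, 39:1243--1285, 2011.

\end{thebibliography}

\end{document}
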